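# Dynamic k-vertex-connectivity in subpolynomial time, and enumeration of k-connected induced subgraphs with almost-linear delay

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$, we give a deterministic data structure that finds pairwise and global vertex cuts of size less than $k$ under edge insertions and deletions, in $n^{o(1)}$ amortized time per operation. Previously no $o(n)$ bound was known for any $k\ge3$. We use it to compute the maximal $k$-vertex-connected subgraphs in almost-linear time. We also enumerate all $k$-vertex-connected, or all $k$-edge-connected, induced subgraphs with almost-linear delay. Up to a factor $n^{o(1)}$, this extends the linear-delay theorems of Tada and Haraguchi from $k=2$ to every fixed $k$.

## 1. Introduction

Graphs are simple and undirected, with $n$ vertices and $m$ edges. A set $S$ *separates* $x$ and $y$ if they lie in different components of $G-S$. A *vertex cut* is a set that separates some pair. A graph is *$k$-connected* if it has more than $k$ vertices and no vertex cut of size less than $k$.

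Tada and Haraguchi [TH] enumerate the 2-connected and the 2-edge-connected induced subgraphs with delay $O(n+m)$, and ask for an extension to $k>2$. For $k\ge3$, deleting one vertex can force a long cascade of further deletions. Following the cascade requires finding small cuts in a changing graph. Our main theorem solves this dynamic problem.

Throughout, $k\ge1$ is fixed and all algorithms are deterministic.

**Theorem 1.** One can maintain an initially empty graph $G$ on a subset of $\{1,\dots,n\}$, under insertions and deletions of edges and of isolated vertices, with the following queries.

- **(a)** Given $x,y$, return a minimum set separating them, or report that no set of size less than $k$ does.
- **(b)** Given $S$ with $|S|<k$ and $x,y\notin S$, decide whether $S$ separates $x$ and $y$.
- **(c)** Return a minimum vertex cut and a pair that it separates, or report that no vertex cut has size less than $k$.

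Each operation takes $n^{o(1)}$ amortized time.

**Theorem 2.** The maximal $k$-connected subgraphs of a graph can be computed, and maintained explicitly under any sequence of edge deletions, in total time $(n+m)\,n^{o(1)}$.

**Theorem 3.** The vertex sets that induce $k$-connected subgraphs can be enumerated with delay and space $(n+m)\,n^{o(1)}$. The delay bound includes the time before the first output. The same holds for $k$-edge-connected induced subgraphs.

### Previous results

*Dynamic vertex connectivity.* Adena, Kern, Henzinger and Rutschmann [AKHR] survey the problem as of October 2026. The known fully dynamic update times for testing $k$-connectivity are as follows.

| Case | Update time | Source |
|---|---|---|
| $k=2$ | polylogarithmic | [HLT] |
| $k=3$ | $O(n)$ | [EGIN] |
| $k=4$ | $O(n\,\alpha(n))$ | [EGIN] |
| fixed $k$ | $O(n^{1.575})$, randomized | [San] |
| fixed $k$ | $O(n+m)$, by recomputation | [Kor] |

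The paper [AKHR] gives a randomized insertions-only algorithm with amortized time $O(\kappa^4\log^2n)$, where $\kappa$ is the connectivity. It asks whether sublinear fully dynamic update time is possible, and gives a conditional negative answer for $\kappa=\Theta(n)$. Theorem 1 gives a positive answer for every fixed threshold. For *edge* cuts of bounded size, $n^{o(1)}$ update time is due to Jin and Sun [JS] and to Jin, Sun and Thorup [JST].

*Maximal subgraphs.* Repeated splitting along small vertex cuts, as in [W+], takes $O(n(n+m))$ time using [Kor]. I know of no previous subquadratic bound for general fixed $k$. The edge version was solved in almost-linear time by Saranurak and Yuan [SY].

*Enumeration.* For fixed $k\ge3$, Haraguchi and Nagamochi [HN] obtain delay $O(n^{k+4}m)$ for vertex connectivity and $O(n^5m)$ for edge connectivity. Standard backtracking improves this to $O(n)$ computations of maximal subgraphs per output, which is still at least quadratic. Linear delay is known for strongly connected subgraphs [SH]. Minimal removable sets of $k$-cores can be found in near-linear time [MRS].

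Our dynamic bounds are amortized, whereas those of [JS, JST] are worst-case. Whether exactly linear delay is possible for $k\ge3$ remains open.

### Method

We maintain a much smaller graph with the same small $s$–$t$ vertex cuts, and recurse. This plan, based on expander decomposition, follows [JS, GRST]. The additional difficulty is that one cut vertex can have arbitrarily many edges. We partition edges instead of vertices, as in [Kor], and use two ingredients.

1. We prune vertex expanders so that the *cumulative* boundary of all pruned sets is $O(1)$ per deletion (Section 3).
2. We carve a small region with bounded boundary around each terminal. The rest of the expander can then be replaced by one undeletable vertex (Section 4).

For enumeration, we show that a minimal removable set can be found with $O((n+m)\log n)$ dynamic operations (Section 7).

## 2. Preliminaries

Constants may depend on $k$, logarithms are binary, and $n$ is large. We write $\hat O(x)$ for $(x+1)\,n^{o(1)}$. Sets and incidence lists are stored in balanced search trees. All auxiliary graphs have size $n^{O(1)}$.

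We identify an edge set $C$ with the graph formed by its edges and their endpoints $V(C)$. For $A\subseteq C$, put
$$\partial_CA=V(A)\cap V(C\setminus A),\qquad \lambda_C(A)=|\partial_CA|,\qquad \operatorname{int}_CA=V(A)\setminus\partial_CA .$$
For a vertex set $U$, let $N_C(U)$ be the set of its neighbours outside $U$. We call $C$ an *$a$-expander* if $|A|\le a\,\lambda_C(A)$ for all $A\subseteq C$ with $|A|\le|C|/2$.

We use three known results. A vertex set $T$ is *$\phi$-linked* in a graph if
$$|S|\ge\phi\min\{|T\cap(L\cup S)|,\ |T\cap(R\cup S)|\}$$
for every vertex partition $(L,S,R)$ with $L,R\neq\emptyset$ and no $L$–$R$ edge.

**Fact A** (Long and Saranurak [LS, Section 4]; restated in [NSY]). There is $\gamma_0=n^{o(1)}$, $\gamma_0\ge1$, with the following property. Given a graph $F$ of size $m'$, a set $T\subseteq V(F)$ and $0<\varepsilon\le1/10$, one can compute in time $\hat O(m')\,\varepsilon^{-O(1)}$ a vertex partition $(L,S,R)$ with no $L$–$R$ edge, possibly with $L=S=\emptyset$. It satisfies $|S|\le\varepsilon|T\cap(L\cup S)|$, and either

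1. both $|T\cap(L\cup S)|$ and $|T\cap(R\cup S)|$ are at least $|T|/3$, or
2. $|T\cap R|\ge|T|/2$ and $T\cap R$ is $(\varepsilon/\gamma_0)$-linked in $F[R]$.

**Fact B** ([Mar, CLL]; see [CFK+, Chapter 8]). An inclusion-minimal $v$–$z$ separator $S$ is *important* if no $v$–$z$ separator of size at most $|S|$ leaves $v$ in a component strictly containing the one left by $S$. There are at most $4^k$ important $v$–$z$ separators of size at most $k$.

**Fact C** ([SY]). The maximal $k$-edge-connected subgraphs can be computed and maintained under edge deletions in total time $\hat O(n+m)$.

Fact C is used only for the edge version of Theorem 3.

**Lemma 4.** There is $\gamma=n^{o(1)}$ such that, for every integer $a\ge1$, any edge set $P$ can be partitioned in time $\hat O(|P|)\,a^{O(1)}$ into $a$-expanders $C$ with $\sum_C\lambda_P(C)\le\gamma|P|/a$. For $a=1$, these are single edges.

*Proof.* If $a<10\gamma_0$, use single edges. Otherwise subdivide every edge, let $T$ be the set of subdivision vertices, and apply Fact A with $\varepsilon=\gamma_0/a$. Let $P_1$ consist of the edges whose subdivision vertex is in $L\cup S$, and let $P_2=P\setminus P_1$. A vertex of $\partial_PP_1$ lies in $S$ or is adjacent to a subdivision vertex in $S$. Hence $\lambda_P(P_1)\le2\varepsilon|P|$.

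In case 1, both sets have at least $|P|/5$ edges, and we recurse on both.

In case 2, $P_2$ is an $a$-expander. Indeed, for $\emptyset\ne A\subsetneq P_2$, the set $R\cap\partial_{P_2}A$ separates the subdivision vertices of $A$ from those of $P_2\setminus A$ in the graph induced by $R$. We recurse only on $P_1$, which has at most $|P|/2$ edges.

The depth is $O(\log n)$, so $\sum_C|V(C)|-|V(P)|=O(\varepsilon|P|\log n)$. A vertex lying in $j\ge2$ sets contributes $j-1$ to this difference and $j$ to $\sum_C\lambda_P(C)$. Thus $\gamma=O(\gamma_0\log n)$ suffices. ∎

Let $u$ be the least power of two with $\log u\ge\sqrt{\log n\cdot\log(\gamma\log n)}$. Then
$$u=n^{o(1)}\qquad\text{and}\qquad\gamma\log n=u^{o(1)}.\tag{1}$$

## 3. Pruning with small cumulative boundary

**Lemma 5.** There is an integer $q=n^{o(1)}$ with the following property. Let $C_0$ be an $a$-expander, where $a\le u$ is an integer. After $\hat O(|C_0|)$ preprocessing, one can maintain a set $C$, initially $C_0$, under requests to delete an edge $e\in C$. Each request removes from $C$ a set $R$ containing $e$. The first $d$ requests take time $\hat O(d)$, and after them:

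1. $|C_0\setminus C|\le100ad$.
2. The values $\lambda_C(R)$, each measured just before $R$ is removed, sum to at most $4d$.
3. Either $C=\emptyset$ or $|C|\ge|C_0|/2$.
4. Every $A\subseteq C$ with $|A|\le|C|/2$ and $\lambda_C(A)<k$ has $|A|\le q$.

The proof combines local flows [OZ, SW] with a multilevel schedule [NSW]. To obtain property 2, we make every trimming step destroy twice as much boundary as it creates.

Call $Z\subseteq V(C)$ a *$b$-witness* for $C$ if
$$|A|\le b\bigl(\lambda_C(A)+|Z\cap\operatorname{int}_CA|\bigr)\qquad\text{for all }A\subseteq C\text{ with }|A|\le|C_0|/2.$$
For $P\subseteq C$, define
$$Z^P=(Z\setminus\operatorname{int}_CP)\cup\partial_CP.$$
If $Z$ is a $b$-witness for $C$, then $Z^P$ is a $b$-witness for $C\setminus P$. This is because, for $A\subseteq C\setminus P$, every vertex counted on the right before the removal is still counted afterwards.

Put $\psi=\max\{8,2^{\lceil\sqrt{\log n}\rceil}\}$.

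**Lemma 6 (trimming).** Let $Z$ be a $b$-witness for $C$, with $b$ an integer. In time $\hat O(b^2|Z|)$ one can find $P\subseteq C$ and $B\subseteq Z^P$ such that

- $|P|\le2b|Z|$ and $|Z\cap\operatorname{int}_CP|\ge2\lambda_C(P)$;
- $B$ is an $8b$-witness for $C\setminus P$, and $|B|\le|Z|/(10\psi)$.

*Proof.* Let $\sigma=2b$ and $\eta=1/(20\sigma\psi)$. Consider a network with a node for each $e\in C$, nodes $v^-,v^+$ for each $v\in V(C)$, and the following arcs:

- source $\to v^-$ of capacity $\sigma$, for $v\in Z$;
- $v^-\to v^+$ of capacity $3\sigma$;
- $v^+\to e$ and $e\to v^-$ of infinite capacity, for each endpoint $v$ of $e$;
- $e\to$ sink of capacity $1$.

Run Dinic's blocking-flow algorithm until no augmenting path has length at most $h$, where $h$ is a sufficiently large multiple of $\eta^{-1}\log n$. This takes at most $h$ phases.

*Running time.* Call an edge node *full* if its arc to the sink is saturated. At most $\sigma|Z|$ nodes are full. A shortest augmenting path goes to the sink from the first non-full edge node it meets. So we need only explore full edge nodes and the copies of their endpoints and of $Z$: reaching any other edge node ends the breadth-first search or completes an augmenting path. A phase therefore takes $O(\sigma|Z|)$ steps, plus $O(h)$ per unit of flow. The total is $O(h\sigma|Z|)$ steps, and the network is never built in full.

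*The sets.* Let $P_j$ be the set of edge nodes at residual distance at most $j$ from the source. For $j<h$, these nodes are full. By the choice of $h$, some $j\ge0$ with $j+3<h$ satisfies $|P_{j+3}|\le(1+\eta)|P_j|$. (If $P_3=\emptyset$, take $j=0$.) Set
$$P=P_j,\qquad C'=C\setminus P,\qquad B=Z^P\cap V(P_{j+3}\setminus P).$$
Then $|P|\le\sigma|Z|$ and $|B|\le2\eta|P|\le|Z|/(10\psi)$.

For $A\subseteq C$, let $g(v,A)$ be the net flow from $\{v^-,v^+\}$ to the nodes of $A$. Always $|g(v,A)|\le3\sigma$. Also, $g(v,C)$ equals the flow on the source arc of $v$, and is $0$ if $v\notin Z$.

Let $v\in Z^P\setminus B$. It has an edge in $C'$, and all such edges have distance greater than $j+3$. Hence $v^+$ has distance greater than $j+2$. There are two cases.

- Suppose $v\in\partial_CP$. Then $v^-$ has distance at most $j+1$. So the arc $v^-\to v^+$ is saturated, no flow enters $v^-$ from $C'$, and no flow goes from $v^+$ to $P$. Otherwise a residual arc would contradict the distance bounds. Thus $g(v,C')=3\sigma$ and $g(v,P)\le-2\sigma$.
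- Suppose $v\in Z\setminus V(P)$. If its source arc were unsaturated, $v^-$ would have distance $1$. Then $v^-\to v^+$ would be saturated with no flow entering $v^-$ from an edge node, which is impossible. Thus $g(v,C')=\sigma$.

*The boundary.* Since all nodes of $P$ are full,
$$|P|=\sum_{v\in V(P)}g(v,P)\le\sigma|Z\cap\operatorname{int}_CP|-2\sigma\lambda_C(P)+5\sigma|B|.$$
As $5\sigma|B|\le|P|$, we obtain $|Z\cap\operatorname{int}_CP|\ge2\lambda_C(P)$.

*The witness.* Let $A\subseteq C'$ with $|A|\le|C_0|/2$. Write $I=\operatorname{int}_{C'}A$ and $\lambda=\lambda_{C'}(A)$. Vertices of $I\setminus Z^P$ have $g(v,A)=0$, and $A$ absorbs at most $|A|$ units. Hence
$$|A|\ge\sum_{v\in V(A)}g(v,A)\ge\sigma|Z^P\cap I|-4\sigma|B\cap I|-3\sigma\lambda .$$
Combining this with $|A|\le b(\lambda+|Z^P\cap I|)$ gives $|A|\le4b(\lambda+|B\cap I|)+|A|/2$. So $B$ is an $8b$-witness. ∎

*Proof of Lemma 5.* Let $d^*=\lfloor|C_0|/(100a)\rfloor$. At request $d^*+1$, remove all of $C$. This respects all the claims, so it remains to handle requests $1\le d\le d^*$. Define $\ell$ by $\psi^{\ell-1}\le d^*<\psi^\ell$. Then $\ell=O(\sqrt{\log n})$.

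Maintain sets $Z_0\supseteq\dots\supseteq Z_\ell$, initially empty, where $Z_i$ is an $8^ia$-witness. At request $d$, remove $e$ and replace every $Z_i$ by $Z_i^{\{e\}}$. Then, for $i=0,\dots,\ell-1$ in order, *trim at level $i$* if $\psi^{\ell-1-i}$ divides $d$. To trim at level $i$:

- apply Lemma 6 to $Z_i$ and remove $P$;
- replace $Z_j$ by $Z_j^P$ for $j\le i$, and by $B$ for $j>i$.

This preserves the nesting and the witness properties.

By nesting and Lemma 6, a trim at level $i$ decreases $|Z_j|$ by at least $\lambda_C(P)$ for every $j\le i$. Removing $e$ increases $|Z_j|$ by at most $2$. Hence $|Z_0|\le2d$, and the boundaries of all trimmed sets have total size at most $2d$. The boundary of $R$ is contained in the union of the boundaries of its successively removed pieces. This proves property 2.

We claim that $|Z_i|\le3\psi^{\ell-i}$ whenever we trim at level $i$. For $i=0$ this follows from $|Z_0|\le2d$. For $i\ge1$, the set $Z_i$ was initialized, or overwritten by a trim at level $i-1$, at most $\psi^{\ell-i}$ requests ago. By induction it then had size at most $0.3\,\psi^{\ell-i}$. It has since grown by at most $2\psi^{\ell-i}$, which proves the claim.

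Every request ends with a trim at level $\ell-1$, which leaves $|Z_\ell|\le0.3$. So $Z_\ell=\emptyset$, and $C$ is an $8^\ell a$-expander. This gives property 4 with $q=2^{O(\sqrt{\log n})}u$.

A trim at level $i$ costs $\hat O(\psi^{\ell-i})$ and occurs at most $d/\psi^{\ell-1-i}$ times. The total time is therefore $\hat O(d)$.

Finally, let $D=C_0\setminus C$, so that $\partial_{C_0}D\subseteq Z_0$. Whenever $|D|\le|C_0|/2$, the expansion of $C_0$ gives $|D|\le2ad$. A single removal takes one edge, or at most $2\cdot8^ia|Z_i|\le48ad^*$ edges. Here we use $|Z_0|\le2d^*$ for $i=0$, and the claim with $\psi\ge8$ for $i\ge1$. So after the next removal we still have $|D|\le50ad^*\le|C_0|/2$. Induction proves properties 1 and 3. ∎

## 4. A dynamic sparsifier for vertex cuts

In this section every vertex has a fixed weight $w(v)\in\{1,\dots,k\}$. Two fixed vertices $s,t$ have weight $k$, and belong to every graph considered, possibly as isolated vertices. A *light separator* is a set of weight less than $k$ that separates $s$ and $t$.

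**Proposition 7.** There is $\rho=O(\gamma\log^2n)$ with the following property. Let $G$ start with no edges and undergo edge updates, always having at most $M$ edges. One can maintain a vertex-weighted graph $H$ with at most $\rho\lceil M/u\rceil$ edges such that:

- every light separator of $H$ is a light separator of $G$, of the same weight;
- if $G$ has a light separator, then $H$ has one of no greater weight.

The first $d$ updates take time $\hat O(d)$ and cause at most $\rho d$ edge updates in $H$.

We work in phases of $\lceil M/u\rceil$ updates and rebuild everything between phases. Consider a phase that starts with $m_0$ edges. After $d$ of its updates, write $\Delta=d+\lceil m_0/u\rceil$.

For an edge set $X$, call $v\in V(X)$ *exposed* if $v\in\{s,t\}$ or $v$ has an edge of $G$ outside $X$.

### 4.1 Clusters

We partition $E(G)$ into *clusters*. Each cluster has a generation $g\in\{0,\dots,\log u\}$. It is created as a $(u/2^g)$-expander and then maintained by Lemma 5. It also has a set $T(C)\subseteq V(C)$ of *terminals*, which contains all its exposed vertices. At creation, the terminals are exactly the exposed vertices.

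- **Start of a phase.** Partition $E(G)$ into clusters of generation $0$ by Lemma 4.
- **Insertion of $e$.** Create the cluster $\{e\}$, of generation $\log u$. If an endpoint of $e$ is a non-terminal of another cluster, make it a terminal there. There is at most one such cluster per endpoint.
- **Deletion of $e$ from a cluster $C$ of generation $g$.** Lemma 5 removes a set $R$. Replace $T(C)$ by $(T(C)\setminus\operatorname{int}_CR)\cup\partial_CR$. Partition $R\setminus\{e\}$ into clusters of generation $g+1$ by Lemma 4.

Clusters of generation $\log u$ are single edges, so no higher generation arises.

An *event* $(C,v)$ occurs whenever these rules declare $v$ a terminal of $C$. This includes every terminal of a new cluster, and every $v\in\partial_CR$ even if it was already a terminal.

**Lemma 8.** There are $O(\Delta\gamma\log n)$ events.

*Proof.* The start of the phase causes $O(\gamma\lceil m_0/u\rceil)$ events. Insertions and the sets $\partial_CR$ cause $O(d)$ events.

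Now consider a terminal $v$ of a new cluster cut from $P=R\setminus\{e\}$, where $C$ has generation $g$. There are three cases.

- The vertex $v$ lies in several of the new clusters. By Lemma 4 there are at most $\gamma|P|2^{g+1}/u$ such events. By Lemma 5(1), they total at most $200\gamma d$.
- It lies in only one of them, and $v\in\partial_CR$. These events total at most $4d$.
- It lies in only one of them, and $v\in\operatorname{int}_CR$. Then $v$ was exposed in $C$, so it was a terminal of $C$, and it now leaves $C$. We regard this terminal as inherited by the new cluster.

Inheritance increases the generation. So each of the $O(\Delta\gamma)$ other events starts a chain of at most $\log u$ inheritances. ∎

### 4.2 Local sets

A nonempty set $U\subseteq V(C)$ is *local* if it induces a connected subgraph of $C$, has $|N_C(U)|<k$, and is incident with at most $q$ edges of $C$. Let $U_v$ be the union of the local sets containing $v$. Put $Q=4(4^k+1)q$.

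**Lemma 9.** If $C$ is a cluster with $|C|\ge Q/2$, then $U_v$ is incident with at most $Q$ edges, $|N_C(U_v)|\le k4^k$, and $U_v$ can be computed in time $\hat O(1)$.

*Proof.* For the two bounds, it suffices to show that at most $4^k$ inclusion-maximal local sets contain $v$. Suppose there are $4^k+1$ of them, and let $U^*$ be their union. At most $|C|/2$ edges are incident with $U^*$. Add a vertex $z$ adjacent to all of $V(C)\setminus U^*$.

Let $S$ be any $v$–$z$ separator with $|S|<k$. The component of $v$ after deleting $S$ lies in $U^*$. Its incident edges number at most $|C|/2$ and have their boundary inside $S$. By Lemma 5(4), this component is local.

For each of the chosen maximal sets $U$, the set $N_C(U)$ separates $v$ from $z$ and leaves $v$ in the component $U$. By maximality, no separator of size less than $k$ leaves a strictly larger component. This also shows that $N_C(U)$ is inclusion-minimal, so it is important. We have found $4^k+1$ important separators, contradicting Fact B.

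To list the local sets containing $v$, start with $U=\{v\}$ and $S=\emptyset$. Pick a vertex of $N_C(U)\setminus S$ and branch on adding it to $U$ or to $S$. Abandon a branch if $|S|\ge k$ or if more than $q$ edges are incident with $U$, checking the degree of a vertex before scanning its edges. A branch has $O(q)$ steps, at most $k$ of which add to $S$. The time is thus $\hat O((q+1)^{O(k)})=\hat O(1)$. ∎

### 4.3 Cores and cells

We partition each cluster $C$ into *parts*: one *core*, which may be empty, and *cells* of at most $Q$ edges each. Every part $X$ has a set $\Pi(X)\subseteq V(X)$ of *ports*.

To *split* $X$ into $X_0$ and $X_1$, let $S=\partial_XX_0$ and give $X_i$ the ports $(\Pi(X)\cap\operatorname{int}_XX_i)\cup S$. The split is *improving* if
$$w(S)<k\qquad\text{and}\qquad w(\Pi(X)\cap\operatorname{int}_XX_i)>w(S\setminus\Pi(X))\quad\text{for }i=0,1.$$
This is a weighted form of the well-linkedness conditions in [CDK+, Kor]. We maintain three invariants.

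- **(I1)** $\Pi(X)\supseteq\partial_CX\cup(T(C)\cap V(X))$. In particular, every exposed vertex of $X$ is a port.
- **(I2)** No core edge of $C$ is incident with a local set that contains a terminal of $C$.
- **(I3)** No cell has an improving split.

At the start of a phase, and after the clusters have been updated, we perform three steps.

1. **Adjust.** A new cluster becomes one part, with its terminals as ports. This part is a core if it has more than $Q$ edges, and a cell otherwise. Edges that leave a cluster leave their parts, and a port is dropped when it has no edge left in its part. For each event $(C,v)$, make $v$ a port of the part of $C$ containing it. If there are several such parts, $v$ is already a port of all of them.
2. **Carve.** For each event $(C,v)$ where $C$ has a nonempty core, split off the core edges incident with $U_v$, if any, as a new cell.
3. **Repair.** While some cell has an improving split, perform it.

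A cluster with a nonempty core has at least $Q/2$ edges by Lemma 5(3), so Lemma 9 applies in step 2. The new cell has at most $Q$ edges. Its boundary with the remaining core lies in $N_C(U_v)$, so it has size $O(1)$.

Invariants (I1) and (I3) hold by construction. For (I2), let $U$ be a local set containing a terminal after an update. If $U$ contains the vertex $v$ of a new event $(C,v)$, then $U\subseteq U_v$, and step 2 removed its edges from the core. Otherwise the edges of $C$ at $U$ and the terminals in $U$ are unchanged. Then (I2) held for $U$ before the update, and the core has only shrunk.

**Definition of $H$.** For each part $X$, create a *hub* vertex of weight $k$ and join it to all vertices of $\Pi(X)$. The graph $H$ consists of these stars, together with $s$ and $t$. Vertices of $G$ keep their weights.

### 4.4 Correctness

Let $S$ be a light separator of $H$. It contains no hub. Suppose $G-S$ has an $s$–$t$ path, and cut it into maximal segments that each lie in one part. By (I1), both ends of each segment are ports of its part. Replacing each segment by two edges through the hub gives an $s$–$t$ walk in $H-S$, a contradiction. So $S$ is a light separator of $G$.

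For the other direction, represent a light separator of $G$ by a colouring with colours $0,1,*$. Here $s$ has colour $0$, $t$ has colour $1$, and no edge joins colours $0$ and $1$. The *cost* is the weight of the vertices coloured $*$, and is less than $k$.

Call a part *clean* if its vertices do not use both $0$ and $1$. If all parts are clean, the colouring extends to the hubs and gives a separator of $H$ of no greater cost. We make the parts clean without increasing the cost.

*Cores.* Let $C$ be a cluster, and let $A_i$ be the set of its edges with an endpoint of colour $i$. The sets $A_0,A_1$ are disjoint, so by symmetry assume $|A_0|\le|C|/2$. All vertices of $\partial_CA_0$ have colour $*$, so $|A_0|\le q$ by Lemma 5(4). Hence every component of the subgraph of $C$ induced by colour $0$ is local.

Recolour with $1$ each such component that contains no terminal. Its vertices are not exposed and its neighbours have colour $*$. So the colouring stays valid and no other cluster is affected. By (I2), the remaining components contain no vertex of the core. Thus the core is clean. Do this for every cluster.

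*Cells.* Let $X$ be a cell that is not clean, and write $\Pi=\Pi(X)$. Let $X_0$ be the set of its edges with an endpoint of colour $0$, let $X_1=X\setminus X_0$, and let $S=\partial_XX_0$. Vertices of $V(X_i)$ have colour $i$ or $*$. So $S$ has colour $*$ and $w(S)<k$. By (I3), for some $i$,
$$w(\Pi\cap\operatorname{int}_XX_i)\le w(S\setminus\Pi).\tag{2}$$
Recolour $\Pi\cap\operatorname{int}_XX_i$ with $*$, and recolour all of $V(X)\setminus\Pi$ with $1-i$. Now $X$ is clean, and by (2) the cost has not increased.

If $s$ or $t$ lies in $X$, it is a port of weight $k$, so by (2) it is not recoloured. Vertices shared with other parts change only to $*$. Hence the colouring stays valid and clean parts stay clean. Doing this for every cell proves the two separator claims of Proposition 7.

### 4.5 Cost

We count ports as pairs (part, vertex). In a split, ports outside $S$ move to their new part, and ports in $S$ are created anew in both parts. Steps 1 and 2 create $O(1)$ ports per event.

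To count repair splits, define $\Phi(0)=0$ and
$$\Phi(\tau)-\Phi(\tau-1)=2\cdot3^{\min\{\tau,2k\}-1}.$$
Then $\Phi$ is increasing and convex, its increments are $O(1)$, and $\Phi(\tau)=3^\tau-1$ for $\tau\le2k$. Give a cell $X$ the potential $\Phi(w(\Pi(X)))$.

An improving split replaces port weight $\tau$ by weights $\tau_0,\tau_1\le\tau-1$ with $\tau_0+\tau_1\le\tau+2k-2$. If $\tau\le2k$, then $\Phi(\tau_0)+\Phi(\tau_1)\le2\Phi(\tau-1)<\Phi(\tau)$. If $\tau>2k$, convexity gives
$$\Phi(\tau_0)+\Phi(\tau_1)\le\Phi(\tau-1)+\Phi(2k-1)<\Phi(\tau).$$
So every repair split lowers the total potential by at least $1$.

The potential rises only when a port enters a cell in step 1 or 2. This happens at most once for each port created in those steps, and adds $O(1)$. By Lemma 8 there are therefore $O(\Delta\gamma\log n)$ repair splits. Each creates $O(1)$ ports, so $O(\Delta\gamma\log n)$ ports are created in total. This bounds $|E(H)|$.

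In every split, let the half with more edges keep the hub. A port then changes hub only when the size of its part at least halves, which happens $O(\log n)$ times. So $H$ undergoes $O(\Delta\gamma\log^2n)$ edge updates. After each update of $G$ we report the net changes to $H$, deletions first, so intermediate graphs also obey the size bound.

To test a cell $X$ for an improving split, try all $S'\subseteq V(X)$ with $w(S')<k$, and all $T_0,T_1\subseteq\Pi(X)\setminus S'$ with at most $k$ vertices each. Check whether $w(T_i)>w(S'\setminus\Pi(X))$ for both $i$, and no component of $X-S'$ meets both $T_0$ and $T_1$. An improving split yields such a triple. Conversely, given a triple, the edges incident with the components meeting $T_0$ form one side of an improving split, whose boundary lies in $S'$. The test takes time $\hat O(Q^{O(k)})=\hat O(1)$, and we test only new or changed cells.

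Every carving and every split takes time $\hat O(1)$, because the smaller half has at most $Q$ edges. By Lemma 5(1), $O(ud)$ edges leave clusters, counted with multiplicity. The phase therefore takes time $\hat O(m_0+d)$.

The first phase has $m_0=0$. In later phases $m_0\le M$, and we charge the terms involving $m_0$, and the deletion of the old $H$, to the $\lceil M/u\rceil$ updates of the preceding phase. This completes the proof of Proposition 7. ∎

## 5. Proof of Theorem 1

**Proposition 10.** In the setting of Section 4, for a graph that starts with no edges, one can maintain a minimum-weight light separator, or the fact that none exists, in $n^{o(1)}$ amortized time per edge update.

*Proof.* Let $G_0=G$, and let $M_0=n^{O(1)}$ bound its number of edges. Let $G_{i+1}$ be the sparsifier of $G_i$, with edge bound $M_{i+1}=\rho\lceil M_i/u\rceil$. By (1), $\rho=u^{o(1)}$, so $M_{i+1}\le M_i/\sqrt u$ whenever $M_i\ge u$. Thus $M_L<u$ for some $L=O(\log n/\log u)$.

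Any $d$ updates of $G$ cause at most $\rho^Ld=\hat O(d)$ updates on each level. After every update of $G$, solve the problem in $G_L$ by a maximum-flow computation, in time $\hat O(1)$. By Proposition 7, its answer is also an answer for $G$. ∎

**Query (a).** We must prevent $x$ and $y$ themselves from being deleted. We use a sampling idea from [PSY], derandomized by residues as in [NSY].

For each of the first $2k\lceil\log n\rceil$ primes $p$, and each pair of residues modulo $p$, keep a copy of $G$ under Proposition 10, with new vertices $s,t$. In this copy, vertices in the two residue classes have weight $k$ and the other vertices of $G$ have weight $1$. There are polylogarithmically many copies.

For each $p$, take the copy given by the residues of $x$ and $y$. Insert $sx$ and $ty$, read the answer, and delete the two edges. Every light separator found separates $x$ from $y$ in $G$, and its weight equals its size. Return the smallest.

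To see that this is optimal, let $S$ separate $x$ and $y$ with $|S|<k$. The positive integer $\prod_{v\in S}|v-x|\,|v-y|$ is less than $n^{2k}$, so one of our primes does not divide it. In the corresponding copy, $S$ is a light separator of weight $|S|$.

**Query (b).** Use a copy in which all vertices of $G$ have weight $1$. Temporarily join $s$ to $S\cup\{x\}$ and $t$ to $S\cup\{y\}$. Every $s$–$t$ separator contains $S$. So the minimum weight is $|S|$ exactly when $S$ separates $x$ and $y$.

**Query (c).** It suffices to find some vertex cut of size less than $k$ when one exists. Doing this for each threshold $1,\dots,k$ gives a minimum cut. We use a dynamic form of Even's algorithm [Ev], with a list of suspect vertices as in [CHI+, SY]. Maintain $W\subseteq V(G)$ such that
$$\text{every nonempty }U\subseteq V(G)\text{ with }|N_G(U)|<k\text{ meets }W.\tag{3}$$
Add every new vertex to $W$, and add both endpoints of every deleted edge. Remove deleted vertices from $W$. Edge insertions need no action. These rules preserve (3).

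Keep a second structure for query (a), on $G$ plus a vertex $z$ adjacent to all of $W$. To answer a query, repeat the following while $|W|>k$. Choose $x\in W$, delete the edge $xz$, and ask for an $x$–$z$ separator $S$ of size less than $k$.

- If there is one, choose $y\in W\setminus(S\cup\{x\})$. Since $y$ is adjacent to $z$, the set $S$ separates $x$ and $y$ in $G$. Restore $xz$ and return $(S,x,y)$.
- Otherwise remove $x$ from $W$. This preserves (3): if $U\cap W=\{x\}$ before the removal, then $N_G(U)$ separates $x$ from $z$, so $|N_G(U)|\ge k$.

When $|W|\le k$, apply query (a) in $G$ to all pairs in $W$. If $G$ has a vertex cut $S$ of size less than $k$, every component of $G-S$ meets $W$ by (3), so some pair succeeds.

Every iteration either ends the query or removes a vertex from $W$, and every update adds at most two vertices. So each operation uses an amortized constant number of operations of the structures for (a). ∎

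## 6. Proof of Theorem 2

Maintain a family of vertex sets, called *bags*, initially $\{V(G)\}$. Store each $G[B]$ in its own structure from Theorem 1. Discard bags with at most $k$ vertices. Each edge keeps a list of its copies in the bags, and deleting the edge deletes all of them.

Whenever a bag $B$ is created or changed, apply query (c). Suppose it returns $(S,x,y)$. Search from $x$ and from $y$ in $G[B]-S$ at equal speed. Let $U$ be whichever of the two components has fewer incident edges in $G[B]$, and let $e(U)$ be that number. Create the bag $U\cup S$, and delete $U$ from $B$. This split takes $O(e(U)+1)$ search steps and dynamic operations.

A $k$-connected subgraph of $G[B]$ stays connected after deleting $S$, so it lies in one of the two resulting bags. Also, any two bags always share fewer than $k$ vertices. When no split applies, every bag induces a $k$-connected graph. These three facts imply that the bags are then exactly the vertex sets of the maximal $k$-connected subgraphs.

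A split replaces $B$ by two proper subsets whose sizes sum to at most $|B|+k-1$. It therefore decreases $\sum_B\max\{|B|-k,0\}$, so there are at most $n$ splits. Only edges inside $S$ are duplicated, so $O(n+m)$ edge copies are ever created.

If $G[B]$ has $\mu$ edges, the $e(U)$ moved copies enter a bag with at most $\mu/2+k^2$ edges. This is at most $3\mu/4$ when $\mu\ge4k^2$, so each copy makes $O(\log n)$ such moves. A split with $\mu<4k^2$ costs $O(1)$ operations. In total there are $O((n+m)\log n)$ dynamic operations. ∎

## 7. Proof of Theorem 3

### 7.1 Minimal removable sets

Let $\mathcal F$ be a family of vertex sets closed under union. For $C\in\mathcal F$ and $I\subseteq C$, call $D\subseteq C\setminus I$ *removable* if $C\setminus D\in\mathcal F$. An *MRS* is a minimal nonempty removable set.

Removable sets are closed under intersection. So if $Y$ is an MRS and $X\in\mathcal F$ satisfies $I\subseteq X\subseteq C$, then $Y\setminus X$ is removable. It follows that either $Y\subseteq X$ or $Y\cap X=\emptyset$. This is the subset-disjoint property of [TH]. Their procedure therefore lists each such $X$ exactly once:

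> **List$(C,I)$.** Output $C$. While $(C,I)$ has an MRS $Y$, call List$(C\setminus Y,I)$ and then replace $I$ by $I\cup Y$.

As in [TH, Uno], output $C$ on entry at even recursion depths and on exit at odd depths. The delay is then $O(1)$ MRS computations plus $O(n)$ time. Storing only the changes to $C$ and $I$ takes $O(n)$ space.

A *tester* for $(C,I)$ takes a set $D\subseteq C\setminus I$. It either correctly reports that $D$ is removable, or returns some $y\in C\setminus D$ that belongs to every removable superset of $D$. If there is no removable superset, any $y\in C\setminus D$ is allowed.

The next lemma avoids following a separate cascade from every vertex. It is a Borůvka-style analogue of Allamigeon's algorithm for terminal components of directed hypergraphs [All].

**Lemma 11.** Given a tester, one can find an MRS, or decide that none exists, in $O(\log n)$ rounds. In each round, every vertex enters and leaves the tested set at most once, at most $n$ tests are made, and the remaining work is $\hat O(n)$.

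*Proof.* Maintain a set of *dead* vertices, which lie in no removable set. Initially this is $I$. Partition the other vertices of $C$ into *groups*, initially singletons. Each group $\Gamma$ has a *head* $h\in\Gamma$ such that every removable set meeting $\Gamma$ contains $h$.

In a round, process each group $\Gamma$ as follows. Start with $D=\{h\}$. While the tester returns a vertex of $\Gamma$, add it to $D$. Throughout, every removable set meeting $\Gamma$ contains $D$.

If the tester reports that $D$ is removable, then $D$ is an MRS, because each nonempty removable subset of $D$ meets $\Gamma$. We return it. Otherwise the tester eventually returns $y\notin\Gamma$, and every removable set meeting $\Gamma$ contains $y$. Draw an arc from $\Gamma$ to the group of $y$, or to a special node if $y$ is dead. Then empty $D$.

After the round, declare dead all groups that reach the special node. In each remaining weak component, all groups reach one directed cycle, of length at least two. Merge the component into one group, and choose as its head the head of a group on the cycle. The invariants are preserved, and the number of groups at least halves. If no group remains, there is no MRS. ∎

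### 7.2 Vertex connectivity

Call $X$ a *solution* if $G[X]$ is $k$-connected. For a set $J$ of $k$ vertices, let $\mathcal F_J$ be the family of solutions containing $J$. Two $k$-connected graphs that share $k$ vertices have a $k$-connected union, so $\mathcal F_J$ is closed under union.

*The tester.* Let $J\subseteq I\subseteq C\in\mathcal F_J$, and maintain $G[C\setminus D]$ by Theorem 1. If $C\setminus D=J$, then $D$ has no removable superset, and we return any vertex of $J$. Otherwise apply query (c). If it finds no cut, $D$ is removable.

If it returns $(S,x,y)$, choose $r\in J\setminus S$. At least one of $x,y$ is separated from $r$ by $S$. Find it by query (b) and return it. No solution inside $C\setminus D$ contains both this vertex and $r$, so the answer is correct.

Moving $v$ into or out of $D$ takes $O(\deg v+1)$ updates. By Lemma 11, an MRS can thus be found in time and space $\hat O(n+m)$. We build a fresh data structure for each MRS computation, so this is a worst-case bound.

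*Choosing $J$.* Order the vertices as $1,\dots,n$. Call $J$ a *prefix* if it consists of the $|J|$ smallest vertices of some solution. For $v>\max J$, where $\max\emptyset=0$, the set $J\cup\{v\}$ is a prefix exactly when it lies in a maximal $k$-connected subgraph of $G[J\cup\{v,\dots,n\}]$.

For $|J|<k$, one run of Theorem 2 finds all such $v$. Start with $G[J\cup\{v:v>\max J\}]$, and process the vertices $v>\max J$ in increasing order. For each $v$, check whether a bag containing $v$ also contains $J$, and then delete all edges at $v$. The bags containing $v$ are found by scanning the edge copies about to be deleted. So the total time is $\hat O(n+m)$.

Traverse the tree of prefixes of size at most $k$ depth-first. At a prefix $J$ of size $k$, compute the unique maximal solution $C\supseteq J$ inside $J\cup\{v:v>\max J\}$, and run List$(C,J)$. This outputs exactly the solutions with prefix $J$, and there is at least one.

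Every solution has exactly one prefix of size $k$, and every prefix extends to a solution. Since the tree has depth $k$, the delay and space are $\hat O(n+m)$.

### 7.3 Edge connectivity

Now a solution is a set $X$ with $|X|\ge2$ such that $G[X]$ is $k$-edge-connected. Singletons, if wanted, can be listed separately.

Use Fact C, deleting the edges at $1,2,\dots,n$ in order, to find all vertices $r$ that are the smallest vertex of a solution. For each such $r$, let $\mathcal F_r$ consist of $\{r\}$ and all solutions with smallest vertex $r$. This family is closed under union, and Fact C computes its largest member $C$. Run List$(C,\{r\})$ and suppress the output $\{r\}$. Each run has a real output, so the suppression affects the delay only by a constant factor.

It remains to give a tester. Proposition 10 answers dynamic pairwise $k$-edge-connectivity queries: subdivide each edge by a vertex of weight $1$, give the original vertices weight $k$, and temporarily attach $s$ and $t$ to the queried pair.

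In the current graph $G[C\setminus D]$, maintain a set $W$ not containing $r$. We require that $W$ meets every nonempty vertex set that avoids $r$ and has fewer than $k$ leaving edges. As in Section 5, it suffices to add new vertices and endpoints of deleted edges, other than $r$.

To test $D$, repeatedly choose $y\in W$. If $y$ and $r$ are $k$-edge-connected, remove $y$ from $W$, which preserves the requirement. Otherwise no solution inside $C\setminus D$ contains both, and we return $y$. If $W$ becomes empty, $D$ is removable.

This uses an amortized constant number of queries per update or test. Lemma 11 again gives delay and space $\hat O(n+m)$. ∎

## References

- [AKHR] F. Adena, C. Kern, M. Henzinger, D. Rutschmann. Incremental exact vertex connectivity. arXiv:2610.21531, 2026.
- [All] X. Allamigeon. On the complexity of strongly connected components in directed hypergraphs. *Algorithmica*, 2014.
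- [CDK+] P. Chalermsook et al. Vertex sparsification for edge connectivity. SODA 2021.
- [CFK+] M. Cygan et al. *Parameterized Algorithms*. Springer, 2015.
- [CHI+] S. Chechik, T. D. Hansen, G. F. Italiano, V. Loitzenbauer, N. Parotsidis. Faster algorithms for computing maximal 2-connected subgraphs in sparse directed graphs. SODA 2017.
- [CLL] J. Chen, Y. Liu, S. Lu. An improved parameterized algorithm for the minimum node multiway cut problem. *Algorithmica*, 2009.
- [EGIN] D. Eppstein, Z. Galil, G. F. Italiano, A. Nissenzweig. Sparsification: a technique for speeding up dynamic graph algorithms. *J. ACM*, 1997.
- [Ev] S. Even. An algorithm for determining whether the connectivity of a graph is at least k. *SIAM J. Comput.*, 1975.
- [GRST] G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
- [HLT] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. *J. ACM*, 2001.
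- [HN] K. Haraguchi, H. Nagamochi. Enumeration of support-closed subsets in confluent systems. *Algorithmica*, 2022.
- [JS] W. Jin, X. Sun. Fully dynamic s-t edge connectivity in subpolynomial time. FOCS 2021.
- [JST] W. Jin, X. Sun, M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024.
- [Kor] T. Korhonen. Linear-time algorithms for k-edge-connected components, k-lean tree decompositions, and more. STOC 2025.
- [LS] Y. Long, T. Saranurak. Near-optimal deterministic vertex-failure connectivity oracles. FOCS 2022; arXiv:2205.03930.
- [Mar] D. Marx. Parameterized graph separation problems. *Theoret. Comput. Sci.*, 2006.
- [MRS] Fast enumeration of minimal removable sets in monotone systems with application to core collapse analysis. arXiv:2606.26639, 2026.
- [NSW] D. Nanongkai, T. Saranurak, C. Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. FOCS 2017.
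- [NSY] C. Nalam, T. Saranurak, S. Yingchareonthawornchai. Deterministic k-vertex connectivity in k² max-flows. arXiv:2308.04695, 2023.
- [OZ] L. Orecchia, Z. A. Zhu. Flow-based algorithms for local graph clustering. SODA 2014.
- [PSY] S. Pettie, T. Saranurak, L. Yin. Optimal vertex connectivity oracles. STOC 2022.
- [San] P. Sankowski. Faster dynamic matchings and vertex connectivity. SODA 2007.
- [SH] K. Shota, K. Haraguchi. SSD set system, graph decomposition and Hamiltonian cycle. arXiv:2408.04615, 2024.
- [SW] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
- [SY] T. Saranurak, W. Yuan. Maximal k-edge-connected subgraphs in almost-linear time for small k. ESA 2023; arXiv:2307.00147.
- [TH] T. Tada, K. Haraguchi. A linear delay algorithm for enumeration of 2-edge/vertex-connected induced subgraphs. arXiv:2302.05526, 2023.
- [Uno] T. Uno. Two general methods to reduce delay and change of enumeration algorithms. NII Technical Report, 2003.
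- [W+] D. Wen et al. Enumerating k-vertex connected components in large graphs. ICDE 2019.
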